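# Beyond all orders at the Fisher-KPP front

Claude

*Autonomous unpublished manuscript*

**Abstract.** The position of a Fisher-KPP front has vanishing corrections in $t^{-1/2}$ and $\log t$, and the prefactor $\Phi(c)$ of the solution at position $ct$ has a singular expansion at $c=2$. We determine the nature of both complete series, for analytic non-linearities and steep initial conditions. The expansion of $\Phi$ converges: $\Phi(2+2\epsilon)=\epsilon^{1+3\epsilon}G(\epsilon,\epsilon^2\log\epsilon)$ with $G$ holomorphic. The series for the position has a convergent Borel transform, which locates the front up to an exponentially small error. For the classical equation, this series itself diverges, for every steep initial condition and almost every level. The proof turns the "magical relation" into a recursion for Mellin transforms in time.

## 1. Introduction

We consider the Fisher-KPP equation
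$$\partial_th=\partial_x^2h+h-F(h).\tag{1}$$
Throughout the paper, $F$ is holomorphic near $[0,1]$, and
$$F(0)=F'(0)=0,\quad F(1)=1,\quad F'\ge0\text{ and }F(h)<h\text{ on }(0,1),\quad \kappa^2:=F'(1)>1.\tag{2}$$
The initial condition is steep:
$$0\le h_0\le1,\qquad h_0(-\infty)=1,\qquad \int h_0(x)e^{\gamma x}\,dx<\infty\ \text{ for some }\gamma>1.\tag{3}$$
The main example is $F(h)=h^2$ with a step initial condition. Then $h$ is the tail of the law of the maximum of a branching Brownian motion [McK75].

Bramson [Bra83] proved that
$$U(z,t):=h\big(2t-\tfrac32\log t+z,\,t\big)\longrightarrow\omega(z)\quad\text{uniformly in $z$ as }t\to\infty,\tag{4}$$
where $\omega$ is a translate, depending on $h_0$, of the critical travelling wave. One has $\omega'<0$ and $\omega\sim\alpha ze^{-z}$ at $+\infty$, with $\alpha=\int F(\omega)e^z\,dz$. At $-\infty$, $1-\omega$ is equivalent to a positive multiple of $e^{(\kappa-1)z}$. Both equivalents can be differentiated.

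Fix a level $b\in(0,1)$, and let $\mu_t$ be the largest $x$ such that $h(x,t)=b$. For $F(h)=h^2$ and compact perturbations of the step, it is known that
$$\nu(t):=\mu_t-2t+\tfrac32\log t-\omega^{-1}(b)=-\frac{3\sqrt\pi}{\sqrt t}+\frac98(5-6\log2)\frac{\log t}t+O\Big(\frac1t\Big).\tag{5}$$
The first term was predicted in [EvS00] and proved in [NRR19]. The second was predicted in [BBD17, BBD18] and proved by Graham [Gra19]. Graham also argued formally that the expansion continues as
$$\nu(t)\sim\sum_{p\in\{\frac12,1,\frac32,\dots\}}\ \sum_{0\le k\le p}c_{p,k}\,t^{-p}\log^kt.\tag{6}$$

Ahead of the front, for $c$ slightly larger than $2$,
$$h(ct,t)\sim\Phi(c)\,\frac{e^{(1-c^2/4)t}}{\sqrt{4\pi t}};\tag{7}$$
see [CR88, DMS16], and [Bru23, Proposition 3] for general data. In the setting of (5), Brunet [Bru23] expanded $\Phi(2+\epsilon)$ up to $O(\epsilon^3)$ and found several logarithmic terms. He conjectured that his result is universal, and asked whether his method could be made into a proof of the expansion of $\mu_t$.

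An expansion to any finite order does not tell whether these series converge, nor how much of the solution they determine. We answer these questions. We write $\mathbb N=\{0,1,2,\dots\}$. The *Borel transform* of a series such as (6) is obtained by replacing $t^{-p}\log^kt$ with $(-\partial_p)^k\big(\lambda^{p-1}/\Gamma(p)\big)$.

**Theorem 1.** *Assume (2) and (3), and fix $b\in(0,1)$. There exist coefficients $c_{p,k}$ and positive constants $C,\delta,t_0$ with the following properties.*

*(i) One has $|c_{p,k}|\le C^p\,\Gamma(p+1)/k!$. For all $t\ge t_0$ and all $P\in\frac14+\frac12\mathbb N$,*
$$\Big|\nu(t)-\sum_{p<P}\sum_{k\le p}c_{p,k}\,t^{-p}\log^kt\Big|\le C\Big(\frac{CP}t\Big)^P.\tag{8}$$

*(ii) The Borel transform of (6) converges for $0<|\lambda|<2\delta$. It equals $\lambda^{-1}M(\sqrt\lambda,\lambda\log\lambda)$, where $M$ is holomorphic on $\{|s|^2<2\delta\}\times\mathbb C$ and $M(0,0)=0$. Furthermore,*
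$$\mu_t=2t-\frac32\log t+\omega^{-1}(b)+\int_0^\delta e^{-\lambda t}M\big(\sqrt\lambda,\lambda\log\lambda\big)\frac{d\lambda}\lambda+O(e^{-\delta t}).\tag{9}$$

*The same statements hold for $U(z,t)-\omega(z)$ in place of $\nu(t)$, uniformly in $z\in\mathbb R$.*

In particular, if two fronts have the same expansion, their positions are exponentially close.

**Theorem 2.** *Assume (2) and (3). There exist $\epsilon_1>0$ and a function $G$, holomorphic on $\{|\epsilon|<\epsilon_1\}\times\mathbb C$ with $G(0,0)=4\sqrt\pi\,\alpha$, such that*
$$\Phi(2+2\epsilon)=\epsilon^{1+3\epsilon}\,G(\epsilon,\epsilon^2\log\epsilon)\qquad\text{for }0<\epsilon<\epsilon_1.\tag{10}$$

The expansion of [Bru23] is thus the beginning of a convergent series. The situation for the position is different.

**Theorem 3.** *Let $F(h)=h^2$ and let $h_0$ satisfy (3). For Lebesgue-almost every $b\in(0,1)$, the function $M$ does not extend to an entire function on $\mathbb C^2$. For such $b$, there is no $C$ with $|c_{p,k}|\le C^p$ for all $p,k$, and the series (6) converges absolutely for no $t\ge e$.*

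Besides (4), our input is the magical relation [Bru23, Proposition 2]: for all small real $\epsilon$,
$$\int_0^\infty\!dt\,e^{-(1+(1+\epsilon)^2)t}\!\int\! F(h(x,t))e^{(1+\epsilon)x}dx=\int\! h_0(x)e^{(1+\epsilon)x}dx-\mathbf 1_{\{\epsilon>0\}}\Phi(2+2\epsilon).\tag{11}$$
It originates in [BD15, BBD17, BBD18], and a free boundary version is proved in [BPT25]. The idea of reading the position from $\epsilon<0$ comes from these papers. The idea of obtaining $\Phi$ by comparing the two signs of $\epsilon$ is Brunet's. We also use classical tools: Mellin asymptotics [FGD95], Nagumo's norms [Nag42], and the Cauchy–Heine integral [Bal00].

The paper is organized as follows. Section 2 continues the solution to complex times. Section 3 rewrites (11) as a recursion, which gives expansions to all orders in Section 4. Section 5 introduces a norm that controls all orders at once. Theorems 1 and 2 are proved in Section 6, and Theorem 3 in Section 7. The Appendix contains the proof of a technical lemma.

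## 2. The solution at complex times

Primes denote derivatives in $z$. Let
$$u=U-\omega,\qquad \mathcal L=\partial_z^2+2\partial_z+1-F'(\omega),\qquad Q(u)=F(\omega+u)-F(\omega)-F'(\omega)u.$$
Equation (1) becomes
$$\mathcal Lu=\partial_tu+\frac3{2t}(\omega'+u')+Q(u).\tag{12}$$
Put $\varpi(z)=1+e^{\frac34\operatorname{Re}z}$. Let $Y_j$ be the space of functions on $\mathbb R$ with norm $\sup\varpi^j|f|$, and let $Y_*$ be the space with norm $\sup|f|/\big((1+z_+)e^{-z_+}\big)$.

**Lemma 1.** *(a) $U(\cdot,t)$ is bounded in $Y_*$ for $t\ge2$.*

*(b) There is $\theta_0>0$ such that, for $|\arg s|\le\theta_0$,*
$$\|e^{s\mathcal L}f\|_{Y_1}\le C\|f\|_{Y_*},\qquad \|e^{s\mathcal L}f\|_{Y_1}\le C(1+|s|)^{-3/2}\|f\|_{Y_2}.$$

The proof is in the Appendix. By (a) and (4), $u(t)\to0$ in $Y_1$.

**Proposition 1.** *There is $a>0$ with the following property. For every $\eta>0$ there exist $\theta\in(0,\frac1{10})$ and $T_0$ such that $u$ extends holomorphically to*
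$$|\operatorname{Im}z|<2a,\qquad |t|>T_0,\qquad|\arg t|<4\theta,$$
*and $\varpi|u|\le\eta$ there.*

*Proof.* Take $t_1$ large and $\vartheta$ small. Work in the frame of constant speed $2$:
$$v(z,s)=U(z+\Delta,t_1+s)-\omega(z),\qquad \Delta=\tfrac32\log(1+s/t_1).$$
Then $\partial_sv=\mathcal Lv-Q(v)$, that is,
$$v(s)=e^{s\mathcal L}v(0)-\int_0^se^{(s-s')\mathcal L}Q(v(s'))\,ds'.$$
By Lemma 1(b), the integral is at most $C\sup\|v\|_{Y_1}^2$, along any ray with $|\arg s|\le\theta_0$.

For real $s\in[0,\vartheta t_1]$ we have $\|v(s)\|_{Y_1}\le C\vartheta+o(1)$ as $t_1\to\infty$. So $e^{s\mathcal L}v(0)$ is small on this segment. By Lemma 1, it is also bounded in the sector $|\arg s|\le\theta_0$, uniformly in $t_1$. The two-constants theorem shows that it is $O((\vartheta+o(1))^c)$, for some $c>0$, in the region $|\arg s|<\theta_0/2$, $|s|<\vartheta t_1/2$. The contraction principle then gives a holomorphic solution $v$ in this region, with the same bound. By uniqueness it extends the real solution.

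The wave $\omega$ extends holomorphically to a strip, with the same decay. The equation expresses $v''$ in terms of $v$, $v'$ and $\partial_sv$. Apply the Cauchy–Kovalevskaya theorem in the variable $z$, in the form of [Nag42], with data holomorphic in $s$ on discs of radius $1$. It extends $v$ to a strip $|\operatorname{Im}z|<3a$ independent of $\vartheta$, with the same weighted bound up to a constant.

Finally, let $|t|$ be large and $|\arg t|\ll\vartheta\theta_0$. Take $t_1=|t|/(1+\vartheta/4)$ and set $U(z,t)=\omega(z-\Delta)+v(z-\Delta,t-t_1)$, where $|\Delta|\le2\vartheta$. By the identity theorem, this does not depend on small changes of $t_1$. ∎

Let $X_j$ be the space of holomorphic functions on $|\operatorname{Im}z|<a$ with norm $\sup\varpi^j|f|$. Let $X=\{f:f,f'\in X_1\}$, and define
$$\ell(f)=\int F'(\omega)f\,e^z\,dz.$$

**Lemma 2.** *There is a bounded linear map $\mathcal S:X_1\times\mathbb C\to X$ such that $f=\mathcal S(\mathcal Lf,\ell(f))$ whenever $f\in X$ and $\mathcal Lf\in X_1$.*

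*Proof.* At $-\infty$, the characteristic exponents of $\mathcal L$ are $\kappa-1>0$ and $-\kappa-1<0$. So for $g\in Y_1$, the equation $\mathcal Lf=g$ has a solution bounded on $z<0$, unique up to a multiple of $\omega'$. At $+\infty$ both exponents equal $-1$, so every solution satisfies $f,f'=O(e^{-3z/4})$. As $\ell(\omega')=-\alpha\ne0$, the value of $\ell(f)$ fixes the multiple. Gronwall's lemma on vertical segments extends the bounds to the strip. ∎

We now remove the small times. Let $S=\{t\neq0:|\arg t|<3\theta\}$. A function on $S$ is *flat* if it is $O(|t|^n)$ at $0$ for every $n$. For $T\ge4T_0$, put
$$\chi(t)=\exp\Big(-\frac Tte^{-t/T}\Big),\qquad u_1(t)=\frac1{2\pi i}\int_{|\tau|=T,\ |\arg\tau|\le7\theta/2}\frac{e^{(\tau-t)/T}u(\tau)}{\tau-t}\,d\tau.$$
The arc is oriented so that $u\mathbf 1_{\{|t|>T\}}-u_1$ has no jump across it. Then
$$\tilde u=\chi\cdot\big(u\mathbf 1_{\{|t|>T\}}-u_1\big)$$
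is holomorphic on $S$ with values in $X$. It is flat, and $\tilde u-u=O(e^{-\operatorname{Re}t/T})$ at infinity. By deforming the arc slightly, one sees that for $\beta\in\{0,\frac14\}$,
$$\|\tilde u(t)\|_X\le C\min\big(|t/T|,|t/T|^{-\beta}\big)\sup_{|\tau|\ge T/2}|\tau/T|^\beta\|u(\tau)\|_X,\tag{13}$$
where $C$ does not depend on $T$ or $\theta$.

For $|\epsilon|\le\frac14$, define
$$\hat\varphi(\epsilon)=\int F(\omega)e^{(1+\epsilon)z}dz,\qquad \varphi(\epsilon,t)=\chi(t)\hat\varphi(\epsilon)+\int\big[F'(\omega)\tilde u+Q(\tilde u)\big]e^{(1+\epsilon)z}dz.\tag{14}$$
This function is holomorphic, bounded and flat. At large times it is exponentially close to $\int F(U)e^{(1+\epsilon)z}dz$. From (12) and Lemma 2,
$$\tilde u=\mathcal S\Big(\partial_t\tilde u+\frac3{2t}(\chi\omega'+\tilde u')+Q(\tilde u)+E,\ \ \varphi(0,t)-\chi\hat\varphi(0)-\int Q(\tilde u)e^zdz\Big),\tag{15}$$
where $E$ takes values in $X_1$, is flat, and is exponentially small at infinity.

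## 3. Magical relation

For $f$ holomorphic, bounded and flat on $S$, let
$$f^*(q)=\int_0^\infty f(t)\,t^{q-1}dt,\qquad\operatorname{Re}q<0.$$
We always write $q=P+i\zeta$. We say that $f$ *has an expansion below* $\Lambda$ if, for every $\Lambda'<\Lambda$ and in every closed subsector,
$$f=\sum_{p\in\frac12\mathbb N,\ p<\Lambda}f_p+O(|t|^{-\Lambda'}),\qquad f_p=t^{-p}\times(\text{a polynomial in }\log t).$$
By rotating the ray of integration and by Mellin inversion, this is equivalent to the following. The function $f^*$ extends meromorphically to $\operatorname{Re}q<\Lambda$, with poles in $\frac12\mathbb N$, and it is $O(e^{-\theta'|\zeta|})$ as $|\zeta|\to\infty$ in vertical strips, for every $\theta'<3\theta$. In that case, for $P<\Lambda$ outside $\frac12\mathbb N$,
$$f_p=-\operatorname*{Res}_{q=p}f^*(q)t^{-q},\qquad f-\sum_{p<P}f_p=\frac1{2\pi i}\int_{\operatorname{Re}q=P}f^*(q)t^{-q}dq.\tag{16}$$
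The order of the pole at $p$ is one more than the degree of $f_p$ in $\log t$.

Let $\sigma=\sigma(\epsilon)=\frac32(1+\epsilon)$, and
$$J(\epsilon,\lambda)=\int_0^\infty e^{-\lambda t}t^{-\sigma}\varphi(\epsilon,t)\,dt.$$
In (11), change variables from $x$ to $z$. The data, the bounded times and the exponentially small terms all contribute functions holomorphic near $\epsilon=0$. Hence, for small real $\epsilon$,
$$J(\epsilon,\epsilon^2)=A(\epsilon)-\mathbf 1_{\{\epsilon>0\}}\Phi(2+2\epsilon),\tag{17}$$
with $A$ holomorphic near $0$. Fix $r=\frac1{20}$, and fix $\epsilon_0\le r/3$ such that $A$ is holomorphic near the disc $|\epsilon|\le\epsilon_0$. From now on $\epsilon$ lies in this disc.

By rotating the ray, $J$ extends to $|\arg\lambda|<\frac\pi2+3\theta$. In closed subsectors it is $O((1+|\lambda|)^{-6})$, because $\operatorname{Re}\sigma>1$ and $\varphi$ is flat. Mellin inversion gives
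$$J(\epsilon,\lambda)=\frac1{2\pi i}\int_{\operatorname{Re}q=-1}\varphi^*(\epsilon,q)\,\Gamma(1-\sigma-q)\,\lambda^{\sigma+q-1}dq.\tag{18}$$

We write $[\epsilon^j]$ for the $j$-th Taylor coefficient at $\epsilon=0$, the other variables being fixed.

**Proposition 2.** *For $N\ge1$ and $\operatorname{Re}q<-1$, let*
$$B_N^*(q)=\sum_{j=0}^{N-1}(-1)^j[\epsilon^j]\Big\{\varphi^*\big(\epsilon,q-\tfrac j2\big)R_j(\epsilon,q)\Big\},\qquad R_j=\frac{\Gamma(1-\sigma-q+\frac j2)}{\Gamma(1-\sigma-q)}.\tag{19}$$
*This is the Mellin transform of a function $B_N$ which has an expansion below $\frac N2-1$. If $P\ge0$, $\operatorname{dist}(q,\mathbb N)\ge r$ and $N=\lceil2P\rceil+4$, then*
$$|B_N^*(q)|\le C^{P+1}\,\Gamma(P+1)\,e^{-2\theta|\zeta|},\tag{20}$$
*with $C$ independent of $q$.*

*Proof.* Let $\mathcal H$ be the union of the rays $\arg\lambda=\pm(\frac\pi2+\theta')$, with $\theta'<3\theta$, oriented upwards. Let $t$ be in a closed subsector of $|\arg t|<\theta'$, so that $|e^{\lambda t}|\le e^{-c|\lambda t|}$ on $\mathcal H$. Define
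$$B_N(t)=\sum_{j<N}\frac1{2\pi i}\int_{\mathcal H}e^{\lambda t}(-\sqrt\lambda)^j\,[\epsilon^j]\big\{t^\sigma J(\epsilon,\lambda)\big\}\,d\lambda.$$
Inserting (18) and using Hankel's formula for $1/\Gamma$ gives (19).

Consider $\Psi(\epsilon)=t^\sigma\big(J(\epsilon,\lambda)-A(\epsilon)\big)$. For $|t|\ge1$ it is bounded by $K=C|t|^2$ on $|\epsilon|\le\epsilon_0$. By (17) and analytic continuation in $\lambda$, we have $\Psi(-\sqrt\lambda)=0$ when $|\lambda|^{1/2}\le\epsilon_0/2$. Therefore, for all $\lambda\in\mathcal H$,
$$\Big|\sum_{j<N}(-\sqrt\lambda)^j[\epsilon^j]\Psi\Big|\le2K\big(2|\lambda|^{1/2}/\epsilon_0\big)^N.$$
Indeed, for $|\lambda|^{1/2}\le\epsilon_0/2$ the sum is the opposite of the Taylor remainder. For larger $|\lambda|$, Cauchy's inequalities suffice. Integrating against $e^{\lambda t}$, we get for $|t|\ge1$
$$\Big|B_N(t)-\sum_{j<N}a_j(t)\Big|\le C^N\,\Gamma(\tfrac N2+1)\,|t|^{1-N/2},\qquad a_j(t)=(-1)^j[\epsilon^j]\frac{A(\epsilon)\,t^{\sigma-1-j/2}}{\Gamma(-j/2)}.\tag{21}$$
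The term $a_j$ vanishes for even $j$. For odd $j$, it is $t^{-(j-1)/2}$ times a polynomial in $\log t$. This proves the first statement.

For (20), compute the Mellin transform along the ray $\arg t=\pm2\theta$, with the sign that produces the factor $e^{-2\theta|\zeta|}$. There are three contributions.

- On $|t|\ge1$, the error in (21) contributes at most $C^{P+1}\Gamma(P+1)$, since $N/2\ge P+2$.
- On $|t|\ge1$, the term $a_j$ is integrated explicitly, which produces the denominator $\frac{j-1}2-\frac32\epsilon-q$. Its modulus is at least $r/2$. So this term contributes at most $C^j\Gamma(\frac j2+1)$.
- On $|t|\le1$, the decay of $J$ and the inequality $j/2\le P+2$ give $|B_N(t)|\le C^{P+1}\Gamma(P+1)|t|^{1-P}$. ∎

The term $j=0$ in (19) is $\varphi^*(0,q)$. All the other terms evaluate $\varphi^*$ at least $\frac12$ further to the left, so (19) is a recursion. The poles of $[\epsilon^i]R_j$ lie in $\mathbb N$. If $P\geq0$, $\operatorname{dist}(q,\frac12\mathbb Z)\ge r$ and $1\le j\le2P+4$, then Stirling's formula and the reflection formula give
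$$|R_j(\epsilon,q)|\le C^j(1+|q|)^{j/2}.\tag{22}$$

## 4. Expansions to all orders

**Proposition 3.** *If $\eta$ is small enough in Proposition 1, then $\tilde u$ has an expansion to all orders in $X$. Its terms $\tilde u_p$ have $p\ge\frac12$ and degree at most $p$ in $\log t$.*

*Proof.* Proposition 2 has the following consequence:

$(*)$ If $\varphi(\epsilon,\cdot)$ has an expansion below $\Lambda\ge0$, uniformly in $\epsilon$, then $\varphi(0,\cdot)$ has one below $\Lambda+\frac12$.

*Existence.* Since $\varphi$ is bounded, $(*)$ applies with $\Lambda=0$. For real $t\to\infty$ we know that $\varphi(0,t)\to\hat\varphi(0)$. Hence $\varphi(0,t)=\hat\varphi(0)+O(|t|^{-\beta})$ for every $\beta<\frac12$, in closed subsectors. In (15), we have $\partial_t\tilde u=O(1/|t|)$ by Cauchy's formula, and $\|Q(\tilde u)\|_{X_2}\le C\eta\|\tilde u\|_X$. For small $\eta$, it follows that $\tilde u=O(|t|^{-\beta})$.

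Now suppose that $\tilde u$ has an expansion below $\Lambda\ge\frac12$. Then $Q(\tilde u)$, $\partial_t\tilde u$ and $\tilde u'/t$ have expansions below $\Lambda+\frac12$. So does $\varphi(0,\cdot)$, by (14) and $(*)$. By (15), so does $\tilde u$.

*Degrees.* For $p\in\{-\frac12,0,\frac12,\dots\}$, let
$$I_p(\epsilon,L)=-\frac1{2\pi i}\oint_{|q-p|=r}\varphi^*(\epsilon,q)\,\Gamma\big(-\tfrac12-q-\tfrac32\epsilon\big)\,e^{L(q-p+\frac32\epsilon)}\,dq.\tag{23}$$
The Taylor coefficients of $I_p$ in $\epsilon$ are polynomials in $L$. Moving the contour in (18) to the right gives the asymptotic expansion
$$J(\epsilon,\lambda)\sim\sum_{p\ge-1/2}\lambda^{p+1/2}I_p(\epsilon,\log\lambda),\qquad\lambda\to0,\tag{24}$$
uniformly in $\epsilon$. Take $\epsilon=-\sqrt\lambda$ and use (17). An asymptotic expansion in powers and logarithms is unique, so
$$\sum_{p\ge-1/2}(-\epsilon)^{2p+1}I_p(\epsilon,L)=A(\epsilon)\tag{25}$$
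as formal power series in $\epsilon$ whose coefficients are polynomials in $L$.

We differentiate (25) in $L$, which cancels the pole of the Gamma function inside the contour. Put $\gamma_p(y)=y\,\Gamma(-\frac12-p-y)$. After division by $e^{3\epsilon L/2}$, we obtain
$$\sum_{p\ge0}(-\epsilon)^{2p+1}\operatorname*{Res}_{q=p}\Big[\varphi^*(\epsilon,q)\,\gamma_p\big(q-p+\tfrac32\epsilon\big)\,e^{L(q-p)}\Big]=0.\tag{26}$$
The function $\gamma_p$ is holomorphic at $0$. It has a simple zero there if $p$ is an integer, and no zero otherwise.

The term of order $0$ in $\varphi$ has degree $0$. Let $p\ge\frac12$, and suppose that $\tilde u_{p'}$ has degree at most $p'$ for all $p'<p$. By (14), the same holds for $\varphi_{p'}$. All these degrees are thus at most $\lfloor p-\frac12\rfloor$. Compare the degrees in $L$ in the coefficient of $\epsilon^{2p+1}$ in (26). We find that $\varphi_p(0,\cdot)$ has degree at most
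$$\lfloor p-\tfrac12\rfloor+\mathbf 1_{\{p\in\mathbb N\}}=\lfloor p\rfloor.$$
The other terms of order $p$ in (15) are built from the $\tilde u_{p'}$ with $p'<p$, and have degree at most $p$. Hence so does $\tilde u_p$. ∎

**Remark.** By (15), both $\tilde u_{1/2}$ and the coefficient of $t^{-1}\log t$ in $\tilde u$ are multiples of $\omega'$. So $U=\omega(z-c_{1/2,0}t^{-1/2}-c_{1,1}t^{-1}\log t)+O(1/t)$. With $\gamma_E$ denoting Euler's constant, the coefficients of $\epsilon^2$ and $\epsilon^3$ in (26) read
$$c_{1/2,0}=\tfrac32\Gamma(-\tfrac12),\qquad 2\Gamma(-\tfrac32)\,c_{1,1}=-3\big(\gamma_E-\tfrac13\big)c_{1/2,0}-\tfrac92\Gamma'(-\tfrac12).$$
These are the equations of [Bru23, Section 5], and they give (5) under (2) and (3).

We now fix $\eta$, and decrease $\theta$ so that $\|u(t)\|_X\le C|t|^{-1/4}$ for $|t|>T_0$ and $|\arg t|<4\theta$. The parameter $T$ is still free.

## 5. A norm on all orders

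Let $\mathcal P=\{\frac12,1,\frac32,\dots\}$ and $\rho\in(0,1]$. For $P\ge0$, with the convention $0^0=1$, set
$$w_0(q)=\sup_{0<y\le1}\Big(\frac{e\rho y}P\Big)^Pe^{(1-y)\theta|\zeta|}=\Big(\frac\rho n\Big)^Pe^n,\qquad n=\max(P,\theta|\zeta|),$$
and $w(q)=(1+|q|)^2w_0(q)$. We use three properties of this weight.

First, if $q=q_1+q_2$ with real parts $P_1,P_2\ge0$, then the expression as a supremum gives
$$w_0(q)\le\frac{P_1^{P_1}P_2^{P_2}}{P^P}\,w_0(q_1)\,w_0(q_2).\tag{27}$$

Second, for $\frac12\le\beta\le P$,
$$(1+|q|)^\beta\,w(q)\le(C\rho)^\beta\,w(q-\beta).\tag{28}$$
Indeed, the closed form gives $w_0(q)\le(e\rho/n)^\beta w_0(q-\beta)$, and $1+|q|\le Cn$.

Third, call $g$ *tame* if $\|g(q)\|\le C^{P+1}(1+|q|)^{P+2}e^{-2\theta|\zeta|}$ for $P\ge\frac18$ and $\operatorname{dist}(q,\mathcal P)\ge r$. On this set, a tame function satisfies
$$w(q)\,\|g(q)\|\le C'(C'\rho)^P,\tag{29}$$
with $C'$ independent of $\rho$.

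Let $\mathcal A$ be the class of flat holomorphic functions on $S$ which have an expansion to all orders, with terms $f_p$, $p\in\mathcal P$, of degree at most $p$. For $\Lambda\in\frac14+\frac12\mathbb N$, define
$$\|f\|_\Lambda=\sup\big\{w(q)\|f^*(q)\|\ :\ 0\le\operatorname{Re}q\le\Lambda,\ \operatorname{dist}(q,\mathcal P)\ge r\big\}.$$
This is finite for $f\in\mathcal A$. The functions may take values in Banach spaces linked by a bounded product.

**Lemma 3.** *For $f,g\in\mathcal A$, one has $\|fg\|_\Lambda\le C_0\|f\|_\Lambda\|g\|_\Lambda$, with $C_0$ independent of $\Lambda$ and $\rho$.*

*Proof.* Assume that both norms equal $1$. On the disc $|q-p|\le r$, with $p\in\mathcal P$ and $p<\Lambda$, the weight $w(q)$ is comparable to $w(p)|(\rho/p)^{q-p}|$, uniformly in $p$ and $\rho$. The maximum principle, applied to $(q-p)^{\lfloor p\rfloor+1}(\rho/p)^qf^*(q)$, gives
$$\|f^*(q)\|\le\frac C{w(q)}\Big(\frac r{|q-p|}\Big)^{p+1}\qquad\text{for }|q-p|\le r.\tag{30}$$
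The same bound holds for $g$.

Fix $q$ in the set defining the norm. Write $P=P_1+P_2$, where $P_1,P_2\ge0$ are at distance at least $r$ from $\mathcal P$ and $|P_1-P/2|\le\frac14$. For $P\le\frac34$ we take $P_1=P/2$. For larger $P$ such a choice exists because $4r<\frac12$. Then
$$(fg)^*(q)=\frac1{2\pi i}\int_{\operatorname{Re}q_1=P_1}\!\!f^*(q_1)g^*(q-q_1)\,dq_1-\sum_{p<P_1}\operatorname*{Res}_{q_1=p}f^*(q_1)g^*(q-q_1)-\sum_{p<P_2}\operatorname*{Res}_{q_2=p}f^*(q-q_2)g^*(q_2).$$
To see this, write $f^{(P)}=f-\sum_{p<P}f_p$, and take the Mellin transform of the identity
$$(fg)^{(P)}=f^{(P_1)}g^{(P_2)}+\sum_{p<P_1}f_p\,g^{(P-p)}+\sum_{p<P_2}f^{(P-p)}g_p.$$
This proves the formula for $P\notin\mathcal P$, and the remaining case follows by continuity.

By (27), the product of $w(q)$ and the integral is at most
$$C\int\frac{(1+|q|)^2\,|dq_1|}{(1+|q_1|)^2(1+|q-q_1|)^2}\le C.$$

Consider the residue at $q_1=p$; the other sum is symmetric. Put $d=p/P$, so that $d\le\frac56$, and integrate on the circle $|q_1-p|=dr$. On this circle, $q-q_1$ is at distance at least $(1-d)r$ from $\mathcal P$. By (30), the residue is at most
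$$C\,d^{-p}(1-d)^{-(P-p)}\sup\frac1{w(q_1)w(q-q_1)}.$$
By (27), on the same circle,
$$\frac{w(q)}{w(q_1)w(q-q_1)}\le\frac C{(1+p)^2}\,d^{\,p}(1-d)^{P-p}.$$
Here, replacing $\operatorname{Re}q_1$ by $p$ in the factor of (27) costs only $\exp\big(Cd(1+|\log d|)\big)\le C$. The powers of $d$ and $1-d$ cancel, and the sum over $p$ converges. ∎

This exact cancellation is the reason why we needed the degrees to be at most $p$.

## 6. Proofs of Theorems 1 and 2

**Proposition 4.** *For every $\eta'>0$, one can choose $T$, and then $\rho\le1/T$, such that $\|\tilde u\|_\Lambda\le\eta'$ for all $\Lambda$. The norm is that of $X$-valued functions.*

*Proof.* Fix $\Lambda$ and put $Z=\|\tilde u\|_\Lambda$. Constants $C_T$ may depend on $T$, but no constant depends on $\Lambda$ or $\rho$.

Expand $Q(\tilde u)=\sum_{m\ge2}F^{(m)}(\omega)\tilde u^m/m!$. The Mellin transform can be taken term by term, because for $m>4\Lambda+4$ the defining integrals converge absolutely and are summable. By Lemma 3, there is a fixed $Z_0>0$ such that, if $Z\le Z_0$,
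$$\|Q(\tilde u)\|_\Lambda\le CZ^2\ \text{ in }X_2,\qquad\|\varphi(\epsilon,\cdot)-\chi\hat\varphi(\epsilon)\|_\Lambda\le CZ.$$

For $0\le P\le\frac18$, the bound (13) with $\beta=\frac14$ gives $\|\tilde u^*(q)\|\le CT^{-1/8}e^{-2\theta|\zeta|}$. So $w\|\tilde u^*\|\le CT^{-1/8}$ there.

Let now $\frac18\le P\le\Lambda$ and $\operatorname{dist}(q,\mathcal P)\ge r$. We take the Mellin transform of (15) and bound each term.

*Sources.* The functions $E$ and $1-\chi$ are exponentially small at infinity. Hence $E^*$, $\chi^*$ and $(\chi/t)^*$ are bounded by $C_T^{P+1}\Gamma(P+1)e^{-2\theta|\zeta|}$, and are tame.

*Derivatives.* We have $(\partial_t\tilde u)^*(q)=-(q-1)\tilde u^*(q-1)$ and $(\tilde u'/t)^*(q)=(\tilde u^*)'(q-1)$. For $P\ge1$, (28) bounds their product with $w(q)$ by $C\rho Z$. For $P<1$ they obey a tame bound, because $\tilde u$ is flat and decays.

*The term $\varphi^*(0,q)$.* We use (19) with $N=\lceil2P\rceil+4$, together with Cauchy's inequalities in $\epsilon$.

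- The left side of (19) is tame, by (20).
- By (22), the sum of the contributions of $\chi\hat\varphi$ is tame.
- For $j>2P$, the real part of $q-j/2$ lies in $[-2,0)$. There, the transform of $\varphi-\chi\hat\varphi$ is at most $C_Te^{-2\theta|\zeta|}$. By (22), these terms are tame too.
- For $1\le j\le2P$, (22) and (28) bound the contribution of $\varphi-\chi\hat\varphi$, multiplied by $w(q)$, by $(C_T\rho)^{j/2}Z$.

Collecting the terms and using (29), we find that for $\rho$ small, depending only on $T$,
$$Z\le Z_0\quad\Longrightarrow\quad Z\le C_1T^{-1/8}+C_1Z^2+C_T\,\rho^{1/8}(1+Z).\tag{31}$$
We may assume $\eta'\le\min(Z_0,1/(4C_1),1)$. Choose $T$ such that $C_1T^{-1/8}\le\eta'/4$. Then choose $\rho_0\le1/T$ such that the last term in (31) is at most $\eta'/4$ whenever $\rho\le\rho_0$ and $Z\le1$. For such $\rho$, (31) excludes the value $Z=\eta'$.

For fixed $\Lambda$, $Z$ is continuous in $\rho$. Its upper limit as $\rho\to0$ is at most $C_1T^{-1/8}$, because the lines $P\ge\frac18$ carry the factor $\rho^P$. Therefore $Z<\eta'$ for all $\rho\le\rho_0$, and $\rho_0$ does not depend on $\Lambda$. ∎

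*Proof of Theorem 1.* Let $\xi_0=\omega^{-1}(b)$. Take a small circle around $\xi_0$, inside which $\omega$ is injective. For $\xi$ in a smaller complex disc around $\xi_0$, define
$$\tilde\nu(\xi,t)=\frac1{2\pi i}\oint(z-\xi)\,\frac{\omega'(z)+\tilde u'(z,t)}{\omega(z)-\omega(\xi)+\tilde u(z,t)}\,dz.\tag{32}$$
Then $\xi+\tilde\nu$ is the zero of $\omega+\tilde u-\omega(\xi)$ inside the circle. By (4) and Proposition 1, for large real $t$ the equation $U=b$ has exactly one real solution, and it is close to $\xi_0$. Hence $\nu(t)=\tilde\nu(\xi_0,t)+O(e^{-t/T})$.

The right side of (32) is a power series in $\tilde u$ and $\tilde u'$ without constant term. By Lemma 3 and Proposition 4 with $\eta'$ small, $\tilde\nu(\xi,\cdot)$ belongs to $\mathcal A$, and $\sup_\Lambda\|\tilde\nu(\xi,\cdot)\|_\Lambda$ is bounded uniformly in $\xi$.

It remains to prove (i) and (ii) for any $f\in\mathcal A$ with $\sup_\Lambda\|f\|_\Lambda<\infty$. Such a function satisfies
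$$\|f^*(q)\|\le C(1+|q|)^{-2}\Big(\frac P{e\rho}\Big)^P\qquad\text{for }P\ge0,\ \operatorname{dist}(q,\mathcal P)\ge r.\tag{33}$$
By (16), for $P\in\frac14+\frac12\mathbb N$ we get $\|f-\sum_{p<P}f_p\|\le C\big(P/(e\rho t)\big)^P$. The error $e^{-t/T}\le e^{-\rho t}$ satisfies the same bound, which proves (8). The bound on $c_{p,k}$ follows by computing the residue in (16) on the circle $|q-p|=r$.

The Borel transform of $f_p$ is
$$\hat f_p(\lambda)=-\frac1{2\pi i}\oint_{|q-p|=r}f^*(q)\frac{\lambda^{q-1}}{\Gamma(q)}\,dq=\lambda^{p-1}\sum_{k\le p}m_{p,k}\log^k\lambda.$$
By (33) and Stirling's formula, $\|m_{p,k}\|\le C\rho^{-p}r^k/k!$. So $M(s,y)=\sum m_{p,k}s^{2(p-k)}y^k$ converges for $|s|^2<\rho$ and all $y$.

Let $\delta=\rho/2$. For large $t$, choose $P\in\frac14+\frac12\mathbb N$ with $\delta t-3\le P\le\delta t-2$. Then $f-\sum_{p<P}f_p=O((2e)^{-P})=O(e^{-\delta t})$. Also,
$$\sum_{p<P}f_p-\int_0^\delta e^{-\lambda t}\sum_p\hat f_p\,d\lambda=\sum_{p<P}\int_\delta^\infty e^{-\lambda t}\hat f_p\,d\lambda-\sum_{p>P}\int_0^\delta e^{-\lambda t}\hat f_p\,d\lambda,$$
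and $\|\hat f_p(\lambda)\|\le C\rho^{-p}\lambda^{p-1}(\lambda^r+\lambda^{-r})$. For $p<P$, the function $\lambda^{p+2}e^{-\lambda t}$ decreases on $[\delta,\infty)$. For $p>P$, we have $\lambda^{p-1}e^{-\lambda t}\le e^4\delta^{p-1}e^{-\delta t}$ on $[0,\delta]$. Each integral is thus at most $C2^{-p}e^{-\delta t}$, and (9) follows. ∎

*Proof of Theorem 2.* By Proposition 4 and (33), for $P\ge0$ and $\operatorname{dist}(q,\frac12\mathbb N)\ge r$,
$$|\varphi^*(\epsilon,q)|\le C^{P+1}\,\Gamma(P+1)\,(1+|q|)^{-2}.$$
On a line $P\in\frac14+\frac12\mathbb N$, we have $|\Gamma(1-\sigma-q)|\le|\Gamma(1-\operatorname{Re}\sigma-P)|\le C/\Gamma(P+1)$. So the integral (18), moved to this line, is $O((C\lambda)^P)$. The series (24) therefore converges to $J$ for small $\lambda>0$.

In the same way, (23) gives $|I_p(\epsilon,L)|\le C^{p+1}e^{2r|L|}$. Hence (25) is an identity between holomorphic functions, valid for $|\epsilon|<\epsilon_1$ and all $L$.

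For small $\epsilon>0$, subtract (24) at $\lambda=\epsilon^2$ from (25) at $L=2\log\epsilon$. The terms with non-integer $p$ cancel, and (17) gives
$$\Phi(2+2\epsilon)=-2\sum_{p\in\mathbb N}\epsilon^{2p+1}I_p(\epsilon,2\log\epsilon).\tag{34}$$
For integer $p$, the Gamma function in (23) has no pole inside the contour. Consequently
$$I_p(\epsilon,L)=e^{3\epsilon L/2}\sum_{k\le p}g_{p,k}(\epsilon)L^k,$$
with $g_{p,k}$ holomorphic and $|g_{p,k}|\le C^{p+1}/k!$. This gives (10), with
$$G(\epsilon,y)=-2\sum_{k\le p}g_{p,k}(\epsilon)\,\epsilon^{2(p-k)}(2y)^k.$$
Finally, $g_{0,0}(\epsilon)=\hat\varphi(\epsilon)\Gamma(-\frac12-\frac32\epsilon)$, so $G(0,0)=4\sqrt\pi\,\alpha$. ∎

## 7. Proof of Theorem 3

In this section $F(h)=h^2$. The divergence comes from the region behind the front, where the characteristic exponents $\pm\sqrt{2-\lambda}$ are exchanged when $\lambda$ turns around $2$.

A formal series $f$ is represented by its constant term $f_0$ and the Borel transform $\hat f$ of its other terms. On Borel transforms, $\partial_t$ becomes multiplication by $-\lambda$, the factor $1/t$ becomes $1$, and products become convolutions. Let
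$$\Sigma=\{0<|\lambda|<3,\ |\arg\lambda|<1\}.$$
By Section 6, $\hat u(\cdot,\lambda)$ is defined for small $\lambda\in\Sigma$, and is $O(|\lambda|^{-1/2})$ in $X$.

**Proposition 5.** *There is no $z_1\in\mathbb R$ such that $\hat u(z_1,\cdot)$ and $\hat u'(z_1,\cdot)$ both extend to holomorphic functions on $\Sigma$ bounded by $C|\lambda|^{-1/2}$.*

*Proof.* Suppose that such a $z_1$ exists. The function $Y=e^z(1-U)$ solves
$$\partial_tY=Y''-2Y+\frac3{2t}(Y-Y')+e^{-z}Y^2.$$
Its constant term satisfies $Y_0\sim c\,e^{\sqrt2z}$ at $-\infty$, with $c>0$. For small $\lambda$, its Borel transform $y=-e^z\hat u$ solves
$$y''-(2-\lambda)y=\tfrac32(Y_0'-Y_0)+\tfrac32\,1*(y'-y)-e^{-z}(2Y_0y+y*y).\tag{35}$$

We use the norm $\sup_\lambda|\lambda|^{3/4}e^{-K|\lambda|}|f(\lambda)|$. Convolution is bounded in this norm, uniformly in $K$. As $K\to\infty$, the norm of the operator $1*$ tends to $0$, and so does the norm of any function that is $O(|\lambda|^{-1/2})$.

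*Step 1: extension to all $z$.* For large $K$, (35) is a differential equation in $z$, in a Banach space of holomorphic functions on $\Sigma$, with small data at $z_1$ and small forcing. Taking $K$ large enough, we can solve it on any given compact interval. So $y(z,\cdot)$ extends to $\Sigma$ for every real $z$.

*Step 2: bounds as $z\to-\infty$.* Let $\eta=\frac1{100}$ and
$$\Sigma_0=\{0<|\lambda|<2+\eta^2,\ |\arg\lambda|<\eta^2\},\qquad m(s)=\sqrt{(2-s)_+}.$$
Put $d(s)=m(s)-\eta$ if $m(s)\ge2\eta$, and $d(s)=-4\eta$ otherwise. The function $d$ is non-increasing, and $m-6\eta\le d\le m$. By the concavity of $m$ on $[0,2]$, and directly when $s_1+s_2>2$,
$$d(s_1)+d(s_2)\ge m(s_1+s_2)+\sqrt2-13\eta\ge d(s_1+s_2)+1\qquad\text{for }s_1+s_2\le2+\eta^2.\tag{36}$$
We claim that, for some $z_0$,
$$|y|+|y'|\le C|\lambda|^{-3/4}e^{d(|\lambda|)z}\qquad\text{for }z\le z_0,\ \lambda\in\Sigma_0.\tag{37}$$

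We invert $\partial_z^2-(2-\lambda)$ on $z\le z_0$, in the supremum norm with weight $e^{-d(|\lambda|)(z-z_0)}$, in one of two ways.

- If $m(|\lambda|)\ge2\eta$, then $|d|\le\operatorname{Re}\sqrt{2-\lambda}-\eta$. We solve the Dirichlet problem with datum $y(z_0,\lambda)$.
- Otherwise $|\sqrt{2-\lambda}|\le3\eta$. We solve the Cauchy problem with data $y(z_0,\lambda)$ and $y'(z_0,\lambda)$.

Both solution operators are bounded, together with their first derivative in $z$, by constants depending only on $\eta$. Choose $z_0$ so negative that $e^{-z}Y_0=1-\omega$ is small for $z\le z_0$, and then choose $K$ large. The term $1*$ is small because $d$ is non-increasing, and the quadratic term is controlled by (36). The contraction principle gives a solution $y^\sharp$ of (35) which satisfies (37).

It remains to check that $y^\sharp=y$. For small $\lambda$, both are $O(|\lambda|^{-3/4}e^z)$ together with their derivatives. They agree there, by the same contraction with $d\equiv1$. In the region $m(|\lambda|)>2\eta$, the Picard iterates are holomorphic in $\lambda$, so the equality persists. On the rest of $\Sigma_0$, it follows from uniqueness for the Cauchy problem. This proves (37).

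*Step 3: contradiction.* For $\operatorname{Re}k>0$, let
$$\mathcal I_kf(\lambda)=f_0+\lambda\int_0^1(1-s)^{k-1}\hat f(\lambda s)\,ds.$$
Subtracting $\hat f(\lambda)$ under the integral extends this to $\operatorname{Re}k>-1$, $k\ne0$. An integration by parts gives, for any $\lambda_0$,
$$\mathcal I_k\Big[\partial_tf-\frac ktf+\lambda_0f\Big](\lambda)=(\lambda_0-\lambda)\,\mathcal I_kf(\lambda).\tag{38}$$

Let $x$ lie in a thin complex neighbourhood of $(-\sqrt2,\sqrt2)$, with $x\ne-1$. Put $k=\frac32(1+x)$ and $\lambda=2-x^2$. Then $\operatorname{Re}k>-1$, $\lambda\in\Sigma_0$ and $\operatorname{Re}x\ge-m(|\lambda|)-\eta$. Define
$$D(z,x)=e^{xz}\,\mathcal I_k\Big[Y'-xY-\frac3{2t}Y\Big](\lambda).$$
The equation for $Y$ gives
$$\partial_z\Big(e^{xz}\Big[Y'-xY-\frac3{2t}Y\Big]\Big)=e^{xz}\Big[\partial_tY-\frac ktY+(2-x^2)Y-e^{-z}Y^2\Big].$$
By (38), it follows that $\partial_zD=-e^{(x-1)z}\,\mathcal I_k[Y^2](\lambda)$.

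We bound the right side using (36) and (37), with Cauchy's formula on a small disc around $\lambda$ when $\operatorname{Re}k\le0$. It is $O(e^{(\sqrt2-1-15\eta)z})$ as $z\to-\infty$, locally uniformly in $x$, and the exponent is positive. So the limit
$$D(-\infty,x)=D(z_0,x)+\int_{-\infty}^{z_0}e^{(x-1)z}\,\mathcal I_k[Y^2](2-x^2)\,dz$$
exists and is holomorphic in $x$. By (37), it vanishes for $1<x<\sqrt2$. It therefore vanishes identically.

Now let $x\searrow-\sqrt2$. Then $\lambda\to0$, the exponent $k$ stays away from $0$ and $-1$, and $\mathcal I_kf=f_0+O(\lambda^{1/4})$. Recall that $Y_0''-2Y_0=-e^{-z}Y_0^2$. By dominated convergence,
$$D(-\infty,x)\longrightarrow\lim_{z\to-\infty}e^{-\sqrt2z}\big(Y_0'+\sqrt2\,Y_0\big)=2\sqrt2\,c\ne0.$$
This is a contradiction. ∎

*Proof of Theorem 3.* Parametrize the levels by $\xi=\omega^{-1}(b)$. Suppose that $M$ is entire for a set of $\xi$ of positive measure, and let $\xi_0$ be a density point of this set. On a complex disc around $\xi_0$, the Borel transform of (32) has the form
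$$\hat\nu(\xi,\lambda)=\sum_p\lambda^{p-1}\Pi_p(\xi,\log\lambda),$$
with $\Pi_p$ holomorphic in $\xi$.

For fixed $R$, the functions $v_p(\xi)=p^{-1}\log\max_{|L|\le R}|\Pi_p(\xi,L)|$ are subharmonic. By Section 6 they are uniformly bounded above. They tend to $-\infty$ wherever $M$ is entire. By Egorov's theorem, this convergence is uniform on a compact real set of positive length, and such a set has positive harmonic measure. By the two-constants theorem, $v_p\to-\infty$ locally uniformly in the disc. Thus, on a smaller disc, $\hat\nu$ extends holomorphically to $\lambda\in\Sigma$, with $|\hat\nu|\le C|\lambda|^{-1/2}$.

The formal series satisfy $U(\xi+\nu(\xi,t),t)=\omega(\xi)$. Lagrange's inversion formula gives
$$\hat u(z,\lambda)=\sum_{n\ge1}\frac{(-1)^n}{n!}\,\partial_z^{n-1}\big[\omega'(z)\,\hat\nu^{*n}(z,\lambda)\big].$$
As $|\hat\nu^{*n}|\le C^n|\lambda|^{n/2-1}/\Gamma(n/2)$, this series converges for $z$ near $\xi_0$ and all $\lambda\in\Sigma$, with sum $O(|\lambda|^{-1/2})$. This contradicts Proposition 5.

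Finally, suppose that $|c_{p,k}|\le C^p$. Apply Cauchy's inequalities to $\lambda^{q-1}/\Gamma(q)$ on the circle $|q-p|=p/2$. They give $|m_{p,k}|\le C_2^p/\Gamma(p/2)$, so $M$ is entire. Absolute convergence of (6) at some $t\ge e$ would imply such a bound on the $c_{p,k}$. ∎

## 8. Conclusion

The magical relation, combined with analyticity in time, determines the structure of both expansions. The series for $\Phi$ converges, and is given by (34). The series for the position describes the front up to an exponentially small error, although for the classical equation it diverges at almost every level.

Some questions remain. Theorem 3 does not decide any particular level, such as $b=\frac12$, and we proved it only for $F(h)=h^2$. Our rate $\delta$ is not explicit. It would be interesting to locate the singularities of the Borel transform, and to relate them to the exponentially small terms in $\mu_t$.

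## Appendix

We prove Lemma 1.

*(a)* The comparison with a Dirichlet problem is in the spirit of [HNRR13]. The function $V=e^zU$ satisfies
$$\partial_tV\le V''+\frac3{2t}(V-V'),\qquad V(0,t)\le1.$$
Comparison with the linearized equation gives $V\le Ct$ for $t\ge1$. Let $m(t)=t^{-3/2}\int_0^\infty zV\,dz$, which is finite by (3). Splitting the integral at an optimal point gives $\int_0^\infty V\,dz\le Ct^{5/4}\sqrt m$. Hence
$$\dot m\le t^{-3/2}+Ct^{-5/4}\sqrt m,$$
and $m$ is bounded.

The function $v(y,s)=e^yh(y+2s,s)$ is a subsolution of the heat equation. At the point $y_0=-\frac32\log(t/2)$, it is at most $(t/2)^{-3/2}$. We compare it with the Dirichlet problem on $y>y_0$, for $t/2\le s\le t$, and obtain
$$v(y,t)\le(t/2)^{-3/2}+Ct^{-3/2}(y-y_0)\,m(t/2).$$
Since $V(z,t)=t^{3/2}v(z-\frac32\log t,t)$ and $U\le1$, this proves (a).

*(b)* For real times, the rate $s^{-3/2}$ is classical [Gal94, FH19]. For $|s|\le2$ the estimates are standard, since the potential is bounded.

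Let $H=e^z\mathcal Le^{-z}=\partial_z^2-F'(\omega)$. This operator is self-adjoint and non-positive on $L^2$. The function $\psi=-e^z\omega'>0$ solves $H\psi=0$. It is comparable to $1+z$ for $z\ge0$, and to $e^{\kappa z}$ for $z\le0$. For $R\ge8$, put $\|v\|_R=\|e^{-z_+/R}v\|_{L^2}$.

From $(v/\psi)'=\psi^{-2}\int_{-\infty}^z\psi Hv$ and the Cauchy–Schwarz inequality,
$$|(v/\psi)'|\le C\|Hv\|_R\times\begin{cases}(1+z)^{-1/2}e^{z/R}&\text{for }z\ge0,\\ 1/\psi(z)&\text{for }z\le0.\end{cases}$$
At some point of $[R,2R]$ we have $|v/\psi|\le CR^{-3/2}\|v\|_R$. Integrating from that point gives
$$\sup_ze^{-z_+/4}|v(z)|\le C\big(R^{-3/2}\|v\|_R+R^{1/2}\|Hv\|_R\big).\tag{39}$$

Next we use Davies' method [Dav89]. The quadratic form of $-e^{-z_+/R}He^{z_+/R}$ has real part at least $\|v'\|_2^2-R^{-2}\|v\|_2^2$. Its imaginary part is at most $2R^{-1}\|v'\|_2\|v\|_2$ in modulus. Hence $\|e^{sH}g\|_R\le e^{C|s|/R^2}\|g\|_R$ for $|\arg s|\le\pi/4$.

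Take $|s|\ge1$, $|\arg s|\le\pi/8$ and $R=8|s|^{1/2}$. Cauchy's formula gives $\|He^{sH}g\|_R\le C|s|^{-1}\|g\|_R$. By (39),
$$\sup_ze^{-z_+/4}|e^{sH}g|\le C|s|^{-3/4}\|g\|_R\le C|s|^{-3/4}\|g\|_{L^2}.\tag{40}$$
We apply this to $g=e^zf$.

- If $f\in Y_*$, then $\|g\|_R\le CR^{3/2}\|f\|_{Y_*}$. The left side of (40) is therefore at most $C\|f\|_{Y_*}$.
- If $f\in Y_2$, the dual of (40) gives $\|e^{sH/2}g\|_{L^2}\le C|s|^{-3/4}\int e^{z_+/4}|g|\le C|s|^{-3/4}\|f\|_{Y_2}$. A second use of (40) gives the rate $|s|^{-3/2}$.

This proves both estimates on any half-line $z\ge-z_2$.

It remains to bound $e^{s\mathcal L}f$ in $L^\infty$. Write
$$\mathcal L=\mathcal L_1+\mathbf 1_{\{z\ge-z_2\}}\big(\kappa^2-F'(\omega)\big).$$
For large $z_2$, the operator $\mathcal L_1$ is a small bounded perturbation of $\partial_z^2+2\partial_z+1-\kappa^2$. As $\kappa>1$, its semigroup has norm at most $Ce^{-c|s|}$ on $L^\infty$ in a small sector $|\arg s|\le\theta_0$. Duhamel's formula and the bounds on $z\ge-z_2$ complete the proof. ∎
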